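\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{Teo}{Theorem}[section]
\newtheorem{Prop}[Teo]{Proposition}
\newtheorem{Lema}[Teo]{Lemma}
\theoremstyle{definition}
\newtheorem{Que}[Teo]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VR}{\mathcal{O}}
\newcommand{\MI}{\mathfrak{m}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Hu}{Hu}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Semistable reduction over valuation rings]{Semistable reduction over valuation rings of large residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
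We prove the birational form of the semistable reduction conjecture in every dimension $d$, provided that the residue characteristic is larger than $(d+1)^d(d+2)!$. The bound depends neither on the variety nor on the ground field. The base may be any valuation ring, of mixed or equal characteristic and of any rank. As a consequence, under the same bound, every valued function field over an algebraically closed valued field lies in the absolute inertia field of a rational function field, and its valuation ring is a directed union of local rings of polystable schemes.
\end{abstract}

\maketitle

\section{Introduction}
Let $(K,\nu)$ be a valued field, $F$ a finitely generated extension of $K$ of transcendence degree $d$, and $\omega$ an extension of $\nu$ to $F$. We are interested in the structure of the extension of valuation rings $\VR_\nu\subseteq\VR_\omega$. For $d=0$, Cutkosky and Novacoski \cite{CN} studied Knaf's criterion for this extension to be essentially finitely generated, and Datta \cite{Da} proved the criterion in general. Their motivation is local uniformization, which concerns $d>0$. There one hopes to exhaust $\VR_\omega$ by finitely generated algebras of a simple shape, after extending $K$ if necessary.

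The expected shape is the following. Let $\Y$ be a scheme of finite presentation over a domain $A$ and $\D\subseteq\Y$ a closed subset. The pair $(\Y,\D)$ is called \textbf{polystable} if $\Y$ is covered by open subsets admitting \'etale morphisms to schemes of the form
\begin{equation}\label{chart}
\Spec A[x_{ij},z_1,\ldots,z_s]/(x_{i0}\cdots x_{ir_i}-\pi_i\mid 1\le i\le m),\qquad 0\ne\pi_i\in A,
\end{equation}
on which $\D$ is given by $z_1\cdots z_r=0$ for some $r$, $0\le r\le s$. If $A$ is a discrete valuation ring and one can take $m=1$ and $\pi_1$ a uniformizer, the pair is called \textbf{strictly semistable}. In that case $\Y$ is regular and its special fiber is a reduced divisor with strict normal crossings.

\begin{Que}\label{que}
Assume that $K$ is algebraically closed.
\begin{description}
\item[(i)] Is every projective model of $F$ over $\VR_\nu$ dominated by a polystable model of $F$?
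\item[(ii)] Is there a transcendence basis $x$ of $F|K$ such that $(F,\omega)$ lies in the absolute inertia field of $K(x)$?
\end{description}
\end{Que}

Item \textbf{(i)} is the semistable reduction problem in the birational form of Abramovich and Karu \cite{AK}. Item \textbf{(ii)} is the problem of elimination of ramification, on which the approach of Knaf and Kuhlmann to local uniformization is based (see \cite{KK} and \cite{Ku}).

In residue characteristic zero the answers are positive, by \cite{Hi}, \cite{KKMS}, \cite{AK} and \cite{ALT}. In residue characteristic $p>0$ they are positive for $d=1$ (see \cite{DM}, \cite{Te1} and \cite{Ku}). In higher dimension, the general results in the literature require a finite extension of $F$ itself. This is the case for the theorems of de Jong \cite{dJ}, Gabber \cite{IT}, Knaf and Kuhlmann \cite{KK} and Temkin \cite{Te2}. Cossart and Piltant \cite{CP} construct regular models for $d=2$ over excellent discrete valuation rings, but the special fibers need not be reduced. Semistable models are known for some classes of varieties when $p$ is large compared with their numerical invariants, such as the genera of a polycurve \cite{Sa} or the degree of a K3 surface (see \cite{LM}). We refer to \cite{Te3} for a discussion of these conjectures.

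We show that it is enough for $p$ to be large compared with the dimension. Set
\[
C(d)=(d+1)^d\,(d+2)!.
\]
We will use the following notation and assumptions:
\begin{equation}\label{sit}
\left\{\begin{array}{ll}
(K,\nu)&\mbox{is an algebraically closed valued field, of any rank,}\\
\VR,\ \MI,\ k&\mbox{are its valuation ring, maximal ideal and residue field,}\\
d&\mbox{is an integer with }{\rm char}\,k=0\mbox{ or }{\rm char}\,k>C(d).
\end{array}\right.
\end{equation}

\begin{Teo}\label{main}
In situation (\ref{sit}), let $\X$ be an integral flat projective $\VR$-scheme with $\dim\X_K=d$, and let $Z\subsetneq\X_K$ be a closed subset. Then there exist a polystable pair $(\Y,\D)$, with $\Y$ integral and projective over $\VR$, and a birational morphism $\Y\to\X$ such that $\D$ contains the preimage of $Z$.
\end{Teo}

For discrete valuations, for instance for $p$-adic fields, this gives the following.

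\begin{Teo}\label{dvr}
Let $A$ be a discrete valuation ring of residue characteristic $p>C(d)$. Let $\X$ be a flat projective $A$-scheme whose generic fiber is geometrically integral of dimension $d$, and $Z$ a proper closed subset of the generic fiber. Then there exist a discrete valuation ring $A'$ dominating $A$, in a finite extension of its quotient field, a projective strictly semistable pair $(\Y,\D)$ over $A'$ and a birational morphism $\Y\to\X_{A'}$ such that $\D$ contains the preimage of $Z$.
\end{Teo}

For extensions of valuation rings we obtain the next result.

\begin{Teo}\label{val}
In situation (\ref{sit}), let $F|K$ be a finitely generated extension of transcendence degree $d$ and $\omega$ an extension of $\nu$ to $F$.
\begin{description}
\item[(i)] $\VR_\omega$ is a directed union of local rings of polystable $\VR$-schemes with function field $F$.
\item[(ii)] There is a transcendence basis $x$ of $F|K$ such that $\VR_\omega$ is a localization of an \'etale algebra over $\VR_\omega\cap K(x)$. In particular, this extension is essentially finitely generated. Finitely many bases suffice for all $\omega$.
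\item[(iii)] If $\omega|\nu$ is immediate, then $F$ lies in the henselization of $K(x)$.
\end{description}
\end{Teo}

Our morphism $\Y\to\X$ may modify the generic fiber, even if that fiber is smooth. We do not prove the stronger conjecture in which it is left unchanged, and we prove nothing for $0<p\le C(d)$.

The main point of the proof, for ${\rm char}\,K=0$, is to find a projection to $\PP^d$ which is tame at \emph{all} valuations extending $\nu$, and whose branch divisor is in turn tame over $\PP^{d-1}$. Its degree is not bounded, but its local degrees on a suitable model are at most $C(d)$. We construct that model by geometric invariant theory in Section \ref{SecChow}, and the projection in Section \ref{SecProj}. The starting point is Mumford's observation \cite{Mu} that stability bounds multiplicities in terms of the dimension. Models with stable or semistable Chow forms were used in arithmetic by Zhang \cite{Zh}. We have to control the discriminant along with the Chow form, and our varieties need not be semistable. Given the projection, we argue by induction on $d$ in Section \ref{SecZero}, following the method of Bogomolov and Pantev \cite{BP} and of Abramovich and de Jong \cite{AdJ}. In Section \ref{SecEnd} we treat ${\rm char}\,K>0$ by lifting, and prove Theorems \ref{dvr} and \ref{val}.

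\section{Preliminaries}
From now on we are in situation (\ref{sit}) and write $C=C(d)$. Recall that a flat $\VR$-scheme of finite type is of finite presentation, and that its special fiber has pure dimension $m$ if its generic fiber does.

\subsection{Log smooth morphisms}
By a \textbf{log regular pair} $(Y,D)$ we mean a noetherian scheme $Y$ with a closed subset $D$ such that the functions invertible on $Y^\circ=Y\setminus D$ form a fine saturated log structure which is log regular. Then $Y$ is normal and $Y^\circ$ is dense. A regular scheme with a strict normal crossings divisor is an example. Base changes of log schemes are taken in the fine saturated category. We will use the following known results.

\begin{Teo}\label{log}
Let $(Y,D)$ be a log regular pair.
\begin{description}
\item[(i)] {\rm(\cite[8.2 and 11.6]{Ka})} A log scheme which is log smooth over $(Y,D)$ is a log regular pair.
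\item[(ii)] {\rm(\cite{Ka}, \cite{Ni})} The normalized blowup of a fractional ideal generated by finitely many units of $Y^\circ$ is a log blowup. In particular, it is log \'etale and is an isomorphism over $Y^\circ$.
\item[(iii)] {\rm(\cite[Theorem 7.6]{Il})} If a finite \'etale cover of $Y^\circ$ is tamely ramified at the generic points of $D$, then the normalization of $Y$ in it is Kummer \'etale over $(Y,D)$.
\end{description}
\end{Teo}

An action of a finite group is called \textbf{tame} if the order of the inertia group at each point is invertible at that point. The Galois group of a Kummer \'etale cover acts tamely.

\begin{Teo}[Gabber, {\cite[Theorem 1.1]{IT}}]\label{gabber}
Let $(Y,D)\to(S,E)$ be a projective log smooth morphism of separated excellent log regular pairs. Let $G$ be a finite group acting tamely on $(Y,D)$ over $S$, and freely on $Y^\circ$. Then there is an equivariant projective birational morphism $h:Y'\to Y$ such that $(Y'/G,h^{-1}(D)/G)$ is log smooth over $(S,E)$.
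\end{Teo}

The next theorem is combinatorial. One first makes the boundary strict by \cite{Ni}, and then subdivides the map of cone complexes as in \cite[Section 8]{AK}. The required subdivision is given by \cite{KKMS} over a discrete valuation ring and by \cite{ALT} in general; see also \cite{Sa}.

\begin{Teo}\label{comb}
Let $A\subseteq\VR$ be a regular ring, $E$ a strict normal crossings divisor on $S=\Spec A$, and $(Y,D)\to(S,E)$ a projective log smooth morphism. There is a regular ring $A'\subseteq\VR$, finitely generated and algebraic over $A$, on which the preimage $E'$ of $E$ is a strict normal crossings divisor, such that the base change of $(Y,D)$ becomes polystable over $A'$ after log blowups. Here $\D$ is the horizontal part of the boundary. If $A$ is a discrete valuation ring dominated by $\VR$ and $E$ is its closed point, the result can be taken strictly semistable over a discrete valuation ring $A'$.
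\end{Teo}

Assume that ${\rm char}\,K=0$. A \textbf{base} is a pair $(S,E)$, where $S=\Spec A$ for a finitely generated regular subring $A\subseteq\VR$, and $E$ is a strict normal crossings divisor.

\begin{Lema}\label{base}
Any finitely many nonzero elements of $\VR$ are regular on $S$ and invertible on $S^\circ$ for some base $(S,E)$.
\end{Lema}
\begin{proof}
Apply \cite[Theorem 8.2]{dJ} to a projective closure over $\Z$ of the spectrum of the ring they generate, and to their zero locus. The function field of the resulting alteration embeds in $K$, because $K$ is algebraically closed. Take an affine neighborhood of the center of $\nu$.
\end{proof}

\subsection{Local degrees}
Let $Y$ be a $k$-scheme of finite type and pure dimension $m$, let $\Phi:Y\to\A^m_k$ be a morphism and $y$ a closed point. If $y$ is isolated in its fiber, the \textbf{local degree} $\deg_y\Phi$ is the generic rank of the henselization of $Y$ at $y$ over that of $\A^m_k$ at $\Phi(y)$. Equivalently, it is the Samuel multiplicity of the ideal generated by the $\Phi_i-\Phi_i(y)$. Otherwise we set $\deg_y\Phi=\infty$.

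The local degree is upper semicontinuous in $y$. Indeed, if $\deg_y\Phi=\delta<\infty$, then $\Phi$ is \'etale locally a finite morphism of generic rank $\delta$, and the local degrees in each of its fibers add up to $\delta$. The same holds jointly in $(y,\Phi)$ when $\Phi$ varies in a family with smooth parameter space $P$. For this, apply the argument to $Y\times P\to\A^m\times P$; local parameters of $P$ form a regular sequence on $Y\times P$, so the multiplicities are unchanged.

\begin{Lema}\label{degree}
Let $\Y$ be a flat $\VR$-scheme of finite type whose generic fiber has pure dimension $m$. Let $\Phi:\Y\to\A^m_\VR$ be a morphism and $y\in\Y(k)$ a point with $\Phi(y)=0$ and $\delta=\deg_y\Phi_k<\infty$. Let $A\to B$ be the induced map of henselized local rings.
\begin{description}
\item[(i)] Every geometric fiber of $\Spec B\to\Spec A$ has at most $\delta$ points.
\item[(ii)] If $\Y_K$ is Cohen--Macaulay and $t\in\A^m(\VR)$ specializes to $0$, then the part of $\Phi_K^{-1}(t)$ which specializes to $y$ has length $\delta$.
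\end{description}
\end{Lema}
\begin{proof}
The ring $A$ is a normal domain and $B$ is finite over it. The localization $A_{\MI A}$ is a valuation ring with the same value group as $\VR$. Hence $B\otimes_AA_{\MI A}$ is torsion free, and so it is free. Therefore $B$ has generic rank $\delta$. Each irreducible component of $\Y$ through $y$ dominates $\A^m_\VR$ for reasons of dimension, so each component of $\Spec B$ dominates $\Spec A$. As $A$ is normal, this gives \textbf{(i)}. In \textbf{(ii)}, $\Phi_K$ is flat where it is quasi-finite. Thus $B\otimes K$ is locally free of rank $\delta$ over $A\otimes K$. Since $\VR$ is henselian, $t$ defines a local homomorphism $A\to\VR$, and $B\otimes_AK$ is the part of the fiber in question.
\end{proof}

\section{Chow forms and discriminants}\label{SecChow}
In Sections \ref{SecChow}, \ref{SecProj} and \ref{SecZero} we assume that ${\rm char}\,K=0$.

Let $W$ be a vector space of dimension $N$ over a field $\kappa$. A \textbf{weight} $\rho$ on $W$ consists of a basis $w_1,\ldots,w_N$ and integers $\rho_1,\ldots,\rho_N\ge0$. Set
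\[
|\rho|=\sum_j\rho_j\quad\mbox{and}\quad\Lambda_\rho=\bigoplus_j\tau^{\rho_j}\kappa[\tau]\,w_j,
\]
where $\tau$ is an indeterminate. For a nonzero polynomial $P$ on $W^r$, define
\[
\ord_\rho P=\min\{\ord_\tau P(s)\mid s\in\Lambda_\rho^r\}\ge0.
\]
This is the order in $\tau$ obtained by substituting $s_i=\sum_jc_{ij}\tau^{\rho_j}w_j$ with indeterminate $c_{ij}$. It is additive on products, and it depends only on the filtration of $W$ by the subspaces $\langle w_j\mid\rho_j\le a\rangle$. When $\kappa$ is algebraically closed, the Hilbert--Mumford criterion says that a homogeneous $P$ is semistable for ${\rm SL}(W)$ if and only if
\begin{equation}\label{HM}
\ord_\rho P\le\frac{\deg P}{N}\,|\rho|\quad\mbox{for all }\rho.
\end{equation}
It suffices to test weights with $\min\rho_j=0$.

Let $Y$ be a projective scheme of pure dimension $m$, embedded by a linear system $W$. Its Chow form $\Ch_Y$ is the polynomial on $W^{m+1}$, defined up to a constant, which vanishes when the $m+1$ sections have a common zero on $Y$.

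\begin{Lema}\label{chow}
Let $Y$ be a smooth projective $K$-scheme of pure dimension $m$, not necessarily connected, $L$ an ample line bundle and $\epsilon>0$. For all large $n$ and every weight $\rho$ on $W=H^0(Y,L^n)$,
\[
\ord_\rho\Ch_Y\le((m+1)!+\epsilon)\,|\rho|.
\]
\end{Lema}
\begin{proof}
For fixed $n$ and $\rho_j$, the bases violating the inequality form a closed subscheme of the scheme of bases. So the statement is invariant under extension of algebraically closed fields, and we may work over $\C$. We use the convexity of the Chow norm, as in \cite{Zh} and \cite{Do}.

Choose a metric on $L$ with positive Chern form $\alpha$, and give $W$ the $L^2$ product for the measure $\alpha^m$. We may take $w_1,\ldots,w_N$ orthonormal without changing the filtration. Let $\alpha_n\in c_1(L^n)$ be the Fubini--Study form. By the expansion of the Bergman kernel \cite{Ze}, we have $\sum|w_j|^2=(1+o(1))\,n^m/m!$ and $\alpha_n/n\to\alpha$, uniformly on $Y$. Neither quantity depends on the orthonormal basis. Hence, uniformly in $\rho$,
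\begin{equation}\label{berg}
M:=\int_Y\frac{\sum\rho_j|w_j|^2}{\sum|w_j|^2}\,\alpha_n^m\le(m!+o(1))\,|\rho|.
\end{equation}

Let $s_0,\ldots,s_m$ be independent standard Gaussian vectors in $W$. Let $e^{\theta\rho}$ multiply $w_j$ by $e^{\theta\rho_j}$, and let $\Psi(\theta_0,\ldots,\theta_m)$ be the expectation of
\[
\log|\Ch_Y(e^{\theta_0\rho}s_0,\ldots,e^{\theta_m\rho}s_m)|.
\]
This function is plurisubharmonic on $\C^{m+1}$ and depends only on the real parts, so it is convex on $\mathbb R^{m+1}$. As a function of $s_0$, the Chow form is proportional to $\prod s_0(z)$, where $z$ runs over the common zeros of $s_1,\ldots,s_m$. By Crofton's formula, the expectation of this zero cycle is $\alpha_n^m$. Thus
\[
\Psi(\theta,0,\ldots,0)-\Psi(0)=\frac12\int_Y\log\frac{\sum e^{2\theta\rho_j}|w_j|^2}{\sum|w_j|^2}\,\alpha_n^m.
\]
By symmetry, all partial derivatives of $\Psi$ at $0$ equal $M$. Convexity gives
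\[
\Psi(\theta,\ldots,\theta)\ge\Psi(0)+(m+1)M\theta.
\]
On the other hand, $\Psi(\theta,\ldots,\theta)\le\theta\ord_\rho\Ch_Y+O(1)$ as $\theta\to-\infty$. Hence $\ord_\rho\Ch_Y\le(m+1)M$, and we conclude by (\ref{berg}).
\end{proof}

Let $X$ be a smooth projective variety over $K$ of dimension $d\ge1$, and $W$ the space of sections of a very ample line bundle. Consider the smooth variety
\[
I=\{(x,s_0,\ldots,s_d)\in X\times W^{d+1}\mid s_1(x)=\cdots=s_d(x)=0\}.
\]
The projection $q:I\to W^{d+1}$ is proper and generically \'etale. The divisor of $\Ch_X$ is the pushforward of $\{s_0(x)=0\}$. For an effective divisor $Y$ on $X$, the divisor of $\Ch_Y(s_1,\ldots,s_d)$ is the pushforward of $\{x\in Y\}$. On $I$ the expression $ds_1\wedge\cdots\wedge ds_d$, with differentials taken along $X$, is a well defined section of a line bundle. We let $\Hu(s_1,\ldots,s_d)$ be an equation for the pushforward of its divisor. This discriminant is known as the Hurwitz form. The following estimate for it is close in spirit to the formulas of Paul \cite{Pa}.

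\begin{Lema}\label{hur}
Let $Y$ be an effective divisor on $X$ such that $Y$ and $Y-K_X$ are very ample. Then for every weight $\rho$ on $W$,
\[
\ord_\rho\Hu\le d\ord_\rho\Ch_X+\ord_\rho\Ch_Y.
\]
\end{Lema}
\begin{proof}
Put $s_i=\sum c_{ij}\tau^{\rho_j}w_j$ for $0\le i\le d$. Let $\Omega$ be the field of Puiseux series in $\tau$ over an algebraic closure of $K(c_{ij})$, with valuation $v$. The $\Omega$-point $s$ lies over the generic point of $W^{d+1}$. So $q^{-1}(s)$ is a finite reduced set $\Sigma\subset X(\Omega)$.

Choose general $Y_+\in|Y|$ and $Y_-\in|Y-K_X|$. They contain the center on $X$ of no point of $\Sigma$. By semicontinuity we also have $\ord_\rho\Ch_{Y_+}\le\ord_\rho\Ch_Y$. Let $\eta$ be a rational $d$-form with divisor $Y_+-Y_-$ and consider the rational function
\[
\Theta=\frac{ds_1\wedge\cdots\wedge ds_d}{\eta\,s_0^d}
\]
on $I$. The divisor of its norm is the pushforward of its divisor. Therefore, up to a factor in $K^\times$,
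\[
\prod_{x\in\Sigma}\Theta(x)=\frac{\Hu(s)\Ch_{Y_-}(s)}{\Ch_X(s)^d\,\Ch_{Y_+}(s)}.
\]
It is enough to prove that $v(\Theta(x))\le0$ for every $x\in\Sigma$.

Trivialize the line bundle near the center of $x$. Choose $j$ such that $u=\tau^{\rho_j}w_j(x)$ has minimal value, so that $v(u)\le v(s_0(x))$. For $1\le l\le d$, the derivation $\partial/\partial c_{lj}$ acts coefficientwise on $\Omega$ and preserves its valuation ring. Applying it to the point $x$, we obtain an integral tangent vector $\xi_l$ at $x$. Differentiation of the equation $s_i(x)=0$ gives $ds_i(\xi_l)=-\delta_{il}u$. Hence
\[
\Theta(x)\,\eta(\xi_1,\ldots,\xi_d)=(-u/s_0(x))^d.
\]
Since $\eta$ is regular at the center of $x$, we get $v(\Theta(x))\le0$.
\end{proof}

The next lemma transfers such estimates from $K$ to $k$. Given a basis of $W$, the \textbf{reduction} $\widetilde P$ of a nonzero polynomial $P$ is obtained by scaling $P$ so that its coefficients generate the unit ideal of $\VR$, and reducing modulo $\MI$. Up to constants, this is compatible with products.

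\begin{Lema}\label{git}
Let $P$ be a nonzero homogeneous polynomial on $W^{d+1}$ and $c$ a positive integer such that $\ord_\rho P\le c|\rho|$ for all weights on $W$. Then $W$ has a basis for which $\ord_\rho\widetilde P\le(c+1)|\rho|$ for all weights on $k^N$.
\end{Lema}
\begin{proof}
Taking all $\rho_j=1$ we see that $\deg P\le cN$. Choose $(c+1)N-\deg P$ linear forms $\lambda_i$ on $W$, any $N$ of which are independent, and set $Q=P\prod_i\lambda_i(s_0)$. Suppose that $\min\rho_j=0$ and $a\ge1$. The linear forms of order at least $a$ span a subspace of dimension $|\{j\mid\rho_j\ge a\}|<N$, and at most that many $\lambda_i$ lie in it. Summing over $a$ gives $\sum_i\ord_\rho\lambda_i\le|\rho|$. Since $\deg Q=(c+1)N$, the polynomial $Q$ is semistable by (\ref{HM}).

Consequently $\widetilde Q$ is semistable in a suitable basis. This is a standard consequence of geometric reductivity \cite{Se}; we recall the argument because $\nu$ is arbitrary. Let $G={\rm SL}_N$ and let $V$ be the space of polynomials of degree $\deg Q$, both over $\Z$. The ring $\Z[V]^G$ has finitely many homogeneous generators of positive degree. Scale $Q$ so that their values at $Q$ lie in $\VR$ and one of them is a unit. Let $B$ be the coordinate ring of the closure of the orbit $G_KQ$ in $V_\VR$. Then $B^G=B\cap K$ is integral over the image of $\VR[V]^G=\VR\otimes\Z[V]^G$ (see \cite{FK} for an arbitrary base ring). That image is $\VR$, so $B\cap K=\VR$ and $\MI B\ne B$. Thus $\Spec B$ is integral and flat with nonempty special fiber. As $K$ is algebraically closed, its $\VR$-points are Zariski dense. One of them lies in the orbit, and its reduction is semistable because an invariant of positive degree does not vanish on it.

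In the corresponding basis, $\ord_\rho\widetilde P\le\ord_\rho\widetilde Q\le(c+1)|\rho|$.
\end{proof}

Now let $Z=Z_1+\cdots+Z_d$ be a sum of smooth divisors on $X$, each possibly disconnected or empty, and set $H=\Hu\cdot\Ch_Z$. A basis of $W$ determines the closure $\X$ of $X$ in $\PP^{N-1}_\VR$. For $x\in\X(k)$, let $W_x\subset k^N$ be the space of linear forms vanishing at $x$. Let $\rho_x$ be the weight which is $0$ on a basis of $W_x$ and $1$ on a further vector, and define
\[
e_x=\ord_{\rho_x}\widetilde{\Ch}_X,\qquad h_x=\ord_{\rho_x}\widetilde H.
\]

\begin{Prop}\label{model}
The very ample system $W$ and its basis can be chosen so that
\[
h_x+d(d+1)e_x\le(d+1)(d+2)!\quad\mbox{for all }x\in\X(k).
\]
\end{Prop}
\begin{proof}
Fix a smooth $Y$ as in Lemma \ref{hur} and an ample $L$, and take $W=H^0(X,L^n)$ with $n$ large. Then $W$ surjects onto the spaces of sections on $Y$ and on each $Z_i$. The image of $\Lambda_\rho$ under such a surjection is $\Lambda_{\rho'}$ for a weight with $|\rho'|\le|\rho|$. So Lemma \ref{chow} applies to $X$, $Y$ and the $Z_i$. Together with Lemma \ref{hur}, it gives
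\[
\ord_\rho H\le\big(d\,(d+1)!+d!+d\cdot d!+o(1)\big)|\rho|=\big((d+1)(d+1)!+o(1)\big)|\rho|.
\]
Hence $P=H\cdot\Ch_X^{d(d+1)}$ satisfies the hypothesis of Lemma \ref{git} with
\[
c=(d+1)^2(d+1)!+1.
\]
Finally, $|\rho_x|=1$ and $c+1\le(d+1)(d+2)!$.
\end{proof}

We will use these numbers in the following form.

\begin{Lema}\label{linear}
Let $x\in\X(k)$. Let $s_0\in k^N$ and $s_1,\ldots,s_d\in W_x$ be general, lift them to $\VR^N$ and set $y=(s_1/s_0,\ldots,s_d/s_0)$. Then $y:\X\setminus\{s_0=0\}\to\A^d_\VR$ is finite and $\deg_xy_k=e_x$. If $R_y$ is the ramification divisor of $y_K$, then $y_*(R_y+Z)$ is defined by a polynomial $b\in\VR[t_1,\ldots,t_d]$ whose image in $k[t_1,\ldots,t_d]$ has order $h_x$ at the origin.
\end{Lema}
\begin{proof}
The $s_i$ have no common zero on $\X_k$, so $y$ is finite. The reduction of $\Ch_X$ is the Chow form of the cycle of $\X_k$. It is invariant under ${\rm SL}_{d+1}$, so in computing its order for $\rho_x$ we may assume that the last $d$ arguments are general in $W_x$. As a function of the first argument, it is then the product of the evaluations at their common zeros, taken with intersection multiplicities. The order is the multiplicity of $x$ in this product, which is $\deg_xy_k$.

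Set $b=H(s_1-t_1s_0,\ldots,s_d-t_ds_0)$, with $H$ scaled as above. The order of its image is $h_x$ by definition. The morphism $y_K$ is the pullback of $q$ along $t\mapsto(s_0,s_1-t_1s_0,\ldots,s_d-t_ds_0)$, and $q$ is finite and flat near the image of this map. Norms of Cartier divisors commute with base change, so $\dv b=y_*(R_y+Z)$.
\end{proof}

\section{Projections with small local degrees}\label{SecProj}
We call a finite morphism \textbf{small} if, \'etale locally on the target, the source is a disjoint union of schemes whose geometric fibers have at most $C$ points. This property is stable under base change. For finitely presented morphisms it also descends through filtered limits, because the number of geometric points in a fiber is a constructible function.

We keep $X$ and $Z$ as above and fix $\X\subseteq\PP=\PP^{N-1}_\VR$ as in Proposition \ref{model}.

\begin{Prop}\label{proj}
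There exist forms $F_0,\ldots,F_d$ of the same degree over $\VR$ with the following properties.
\begin{description}
\item[(i)] They define a small finite morphism $\phi:\X\to\PP^d_\VR$.
\item[(ii)] Let $R\subset X$ be the union of $Z$ and the ramification locus of $\phi_K$, and $\overline R$ its reduced closure in $\X$. Then $F_0,\ldots,F_{d-1}$ define a small finite morphism $\overline R\to\PP^{d-1}_\VR$.
\end{description}
\end{Prop}

The special fiber $\X_k$ may be nonreduced, so the limit of the ramification locus cannot be read from it. We will instead specialize the universal ramification divisor.

Let $\mathcal T\to\PP$ be the vector bundle of $d$-tuples $\xi=(\xi_1,\ldots,\xi_d)$ of relative cotangent vectors. On the smooth variety $\mathcal T|_X$, consider the sum of the pullback of $Z$ and the divisor where $\xi_1\wedge\cdots\wedge\xi_d$ vanishes on the tangent space of $X$. Let $\RR\subset\mathcal T$ be its schematic closure. It is flat over $\VR$ of pure relative dimension $m=d(N-1)+d-1$. It is stable under ${\rm GL}_d$, and $\RR_K$ is Cohen--Macaulay.

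Let $x\in\X(k)$ and let $f=(f_1,\ldots,f_d)$ be regular functions near $x$ on $\PP_k$. Trivializing $\mathcal T$ near $x$, we obtain a morphism
\[
\Phi_f(z,\xi)=\big(\xi-df(z),\,f_1(z),\ldots,f_{d-1}(z)\big)
\]
from an open subset of $\RR_k$ to $\A^m_k$. Let $\mu(x,f)$ be its local degree at $(x,df(x))$, or $0$ if this point is not in $\RR_k$. We say that $f$ is \textbf{good at $x$} if
\[
\deg_x(f|_{\X_k})\le C\quad\mbox{and}\quad\mu(x,f)\le C.
\]
This does not depend on the trivialization. It is an open condition in families, and it is unaffected by adding constants to $f$ or multiplying $f$ by an element of $k^\times$.

\begin{Lema}\label{test}
For each $x\in\X(k)$ there is a vector space of dimension $d+1$ of tuples $f$ vanishing at $x$, all of whose nonzero elements are good at $x$.
\end{Lema}
\begin{proof}
Take $y$ and $b$ as in Lemma \ref{linear}; we use the same letters for their reductions. On the chart $s_0\ne0$, the tuple $dy$ is a general constant matrix of size $d\times(N-1)$. Since $\dim\RR_k=m$, the set
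\[
\Sigma=\{z\in\X_k\mid s_0(z)\ne0,\ (z,dy)\in\RR_k\}
\]
has dimension less than $d$. Let $b'$ be a nonzero polynomial vanishing on $y(\Sigma)$. Choose $a\in(k^\times)^d$ such that, for $1\le j\le d+1$, the initial forms of $b$ and $b'$ at the origin vanish at no point $\zeta$ with $(\zeta_1^j,\ldots,\zeta_d^j)=a$.

For $\psi\in k[T]$ of degree at most $d+1$ with $\psi(0)=0$, define $g:\A^d\to\A^d$ by
\[
g_i=\frac{\psi(t_i)}{a_i}-\frac{\psi(t_d)}{a_d}\quad(i<d),\qquad g_d=\psi(t_d),
\]
and set $f=g\circ y$. These tuples form a vector space of dimension $d+1$. Suppose that $\psi\ne0$ has order $j$ at $0$. Then
\[
\deg_x(f|_{\X_k})=j^de_x\le(d+1)^{d-1}\cdot d(d+1)e_x\le C
\]
by Proposition \ref{model}.

Let $\Gamma$ be the scheme $g_1=\cdots=g_{d-1}=0$ and let $J$ be the Jacobian of $g$, which is proportional to $\prod\psi'(t_i)$. Note that $j\ne0$ in $k$. The initial forms of $g_1,\ldots,g_{d-1}$ cut out the lines through the points $\zeta$ above. The initial forms of $b$, $b'$ and $J$ vanish identically on none of these lines. Hence $\Gamma$ meets $\{b'J=0\}$ near the origin at most in the origin, and the local intersection numbers there are
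\begin{equation}\label{numbers}
(\Gamma\cdot b)_0=j^{d-1}h_x,\qquad(\Gamma\cdot J)_0=j^{d-1}d(j-1).
\end{equation}
Let $z\in\X_k$ be near $x$, with $z\ne x$ and $y(z)\in\Gamma$. Then $z\notin\Sigma$ and $dg$ is invertible at $y(z)$. By ${\rm GL}_d$-invariance, $(z,df(z))\notin\RR_k$. Thus $\mu(x,f)$ is finite.

Lift $\psi$ and $a$ to $\VR$, keeping $\psi(0)=0$. By Lemma \ref{degree} \textbf{(ii)}, $\mu(x,f)$ is the total intersection number on $X$ of $y^{-1}(\Gamma)$ with the divisor
\[
R_y+Z+y^*\dv J
\]
at the points specializing to $x$. These points lie over points of $\A^d(\VR)$ specializing to the origin. By the projection formula and Lemma \ref{linear}, the contribution of $R_y+Z$ is at most the total intersection number of $\Gamma$ and $\dv b$ at the latter points. By Lemma \ref{degree} \textbf{(ii)} for $y$, the contribution of $y^*\dv J$ is $e_x$ times the corresponding number for $\dv J$. The same lemma for $(g_1,\ldots,g_{d-1},b)$ and $(g_1,\ldots,g_{d-1},J)$ shows that these two totals are the numbers (\ref{numbers}). Therefore
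\[
\mu(x,f)\le j^{d-1}\big(h_x+d(j-1)e_x\big)\le(d+1)^{d-1}\cdot(d+1)(d+2)!=C.\qedhere
\]
\end{proof}

Let $\mathfrak n_x$ denote the maximal ideal of $x$ in $\PP_k$.

\begin{Lema}\label{jets}
There is an integer $M$, independent of $x$, such that goodness of $f$ at $x$ depends only on the class of $f-f(x)$ in $(\mathfrak n_x/\mathfrak n_x^M)^{\oplus d}$. The classes which are not good form a closed subset of codimension at least $d+1$.
\end{Lema}
\begin{proof}
Suppose that $0<\mu(x,f)\le C$. Let $(B,\mathfrak n)$ be the completed local ring of $(\RR_k)_{\rm red}$ at $(x,df(x))$ and $\mathfrak a$ the ideal of the fiber of $\Phi_f$. The ring $B$ is finite and torsion free, of rank at most $C$, over a power series ring. Each $u\in\mathfrak n$ satisfies its characteristic polynomial, whose non-leading coefficients are nonunits of that ring. So $u^C\in\mathfrak a$, and $\mathfrak n^{M_0}\subseteq\mathfrak a$ for $M_0=C\dim\mathcal T_k$. By Nakayama's lemma, changing $f$ by elements of $\mathfrak n_x^{M_0+2}$ does not change $\mathfrak a$. The multiplicity of an ideal is determined by its restrictions to the reduced components, so $\mu(x,f)$ is unchanged too. The condition $\mu(x,f)=0$ depends only on $df(x)$, and the argument for $\deg_x(f|_{\X_k})$ is the same as the one above. We may therefore take $M=M_0+2$.

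The classes which are not good form a closed cone. Since $M>d+1$, the space of Lemma \ref{test} embeds in $(\mathfrak n_x/\mathfrak n_x^M)^{\oplus d}$. It meets the cone only at the origin, which gives the bound on the codimension.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proj}]
Let $\mathcal V$ be the space of tuples $(F_0,\ldots,F_d)$ of forms of degree $M$ over $k$. Where $F_i\ne0$, let $f^{(i)}$ be the tuple of the $F_l/F_i$, $l\ne i$, in increasing order of $l$. For fixed $x$ and $F_i$ with $F_i(x)\ne0$, the class of $f^{(i)}$ modulo $\mathfrak n_x^M$ is a surjective linear function of the other forms. Hence each of the following conditions defines a locally closed subset of codimension at least $d+1$ in $\X_k\times\mathcal V$:
\begin{itemize}
\item all the $F_l$ vanish at $x$;
\item $F_i(x)\ne0$ and $f^{(i)}$ is not good at $x$, for a given $i$;
\item $F_d(x)\ne0$, $f^{(d)}(x)=0$ and $(x,df^{(d)}(x))\in\RR_k$.
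\end{itemize}
For the second we use Lemma \ref{jets}, and for the third that $\RR_k$ has codimension one in $\mathcal T|_{\X_k}$. As $\dim\X_k=d$, a general tuple satisfies none of these conditions at any point. Lift such a tuple to $\VR$.

The forms have no common zero on $\X$, so $\phi$ is finite. Where $F_i\ne0$, the section $df^{(i)}$ of $\mathcal T$ maps $R$ into $\RR_K$, and therefore it maps $\overline R$ into $\RR$. Since the third condition never holds, $F_0,\ldots,F_{d-1}$ have no common zero on $\overline R$, and they define a finite morphism. Where $F_i\ne0$ with $i<d$, the section $df^{(i)}$ identifies $\overline R$, as a scheme over $\A^{d-1}$, with a closed subscheme of $\Phi_{f^{(i)}}^{-1}(\{0\}\times\A^{d-1})$.

Lemma \ref{degree} \textbf{(i)} now shows that both finite morphisms are small over the henselization of the target at any closed point. They are therefore small over an \'etale neighborhood of each closed point, and these neighborhoods cover the target.
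\end{proof}

\section{Proof of Theorem \ref{main} in characteristic zero}\label{SecZero}
Let $U$ be an integral $K$-variety. A \textbf{log model} of $U$ consists of a base $(S,E)$, a projective log smooth morphism $(Y,D)\to(S,E)$ with $Y^\circ_K$ integral, and a birational morphism $Y^\circ_K\to U$. Since $Y^\circ$ is dense in $Y$ and smooth over $S^\circ$, the scheme $Y$ is integral.

By Lemma \ref{base} and base change, we may always enlarge the base of a log model. In this way we can arrange that finitely many given objects of finite presentation over $\VR$ are defined over $S$, and that finitely many such objects over $K$ are defined over $S^\circ$.

\begin{Prop}\label{logmodel}
Every integral $K$-variety $U$ of dimension $d$ has a log model.
\end{Prop}
\begin{proof}
We argue by induction on $d$, which is possible because $C(d)$ is increasing. For $d=0$ take $Y=S$. Let $d\ge1$. By \cite{Hi} there are a smooth projective variety $X$ and a strict normal crossings divisor $Z$ such that $X\setminus Z$ is a dense open subset of $U$. Blowing up the strata of $Z$ in order of increasing dimension, we may assume that $Z$ is a sum of $d$ smooth divisors, one for each dimension of strata. Take $\X$, $\phi$ and $R$ as in Proposition \ref{proj}, and set $t_i=F_i/F_0$.

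The hypersurface $\phi(R)$ does not contain $(0:\cdots:0:1)$. So its union with $\{t_d(t_d-1)=0\}$ is defined in $\A^d_K$ by a squarefree polynomial $\beta$ which is monic in $t_d$. Let $V\subseteq\A^{d-1}_K$ be the dense open subset where the discriminant of $\beta$ is nonzero, and set
\[
V_1=(V\times\A^1)\setminus\{\beta=0\},\qquad X_1=\phi^{-1}(V_1)\subseteq U.
\]
Then $\{\beta=0\}$ is finite \'etale over $V$, and $X_1$ is finite \'etale over $V_1$.

Let $(Y,D)\to(S,E)$ be a log model of $V$, with $S=\Spec A$. Enlarge the base so that the following hold:
\begin{itemize}
\item $C!$ is invertible in $A$;
\item the two morphisms of Proposition \ref{proj} come from small finite morphisms over $A$;
\item $V$, $\beta$, the two finite \'etale covers and the morphism $Y^\circ\to V$ are defined over $S^\circ$, compatibly with the preceding item.
\end{itemize}
We keep the same letters for these objects, and we let $K_0$ be the quotient field of $A$.

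\medskip\noindent\textit{Step 1: tameness.}
Let $L$ be the splitting field of $\beta$ over $K_0(t_1,\ldots,t_{d-1})$ and $G$ its Galois group. Consider any valuation ring of $K_0(t_1,\ldots,t_{d-1})$ containing $A$. The spectrum of its strict henselization maps to $\PP^{d-1}_A$ and lifts to every \'etale cover. By smallness, the inertia group has orbits of size at most $C$ on the geometric generic fiber of $R$. The roots of $\beta$ are $0$, $1$ and the values of $t_d$ on this fiber. So the inertia subgroup of $G$ embeds in a product of symmetric groups on at most $C$ letters, and its order is invertible in $A$. Thus $L$ is tamely ramified at every valuation ring containing $A$. The same argument for $\phi$ shows that $K_0(X_1)|K_0(t_1,\ldots,t_d)$ is tamely ramified at every valuation ring containing $A$.

\medskip\noindent\textit{Step 2: separating the roots of $\beta$.}
Let $Y'$ be the normalization of $Y$ in $L$. By Step 1 and Theorem \ref{log} \textbf{(iii)}, it is Kummer \'etale over $(Y,D)$. The group $G$ acts tamely on $Y'$ and freely on $Y'^\circ$. Over $Y'^\circ$, the roots of $\beta$ together with $\infty$ give $n\ge3$ disjoint sections of $\PP^1$. We obtain a morphism $Y'^\circ\to M_{0,n}$ which is equivariant for the permutation action of $G$.

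The cross ratios embed $\overline M_{0,n}$ in a product of projective lines over $\Z$ (see \cite{GHP}), and they are units on $Y'^\circ$. Replace $Y'$ by the normalized blowup of the product of the fractional ideals $(1,u)$, where $u$ runs over all cross ratios. This is equivariant, the action remains tame, and $Y'$ remains log smooth over $(S,E)$ by Theorem \ref{log} \textbf{(ii)}. We now have a morphism of log schemes $Y'\to\overline M_{0,n}$.

Let $P\to Y'$ be the pullback of the universal curve $\overline M_{0,n+1}\to\overline M_{0,n}$, which is projective and log smooth. The group $G$ acts on $P$, and it acts tamely because it does so on $Y'$. Moreover $P^\circ=Y'^\circ\times_VV_1$, with $G$ acting through the first factor.

\medskip\noindent\textit{Step 3: returning to $X$.}
Apply Theorem \ref{gabber} to $P$. We obtain a projective log smooth pair $(Q,D_Q)$ over $(S,E)$ with birational morphisms
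\[
Q^\circ\lra P^\circ/G=Y^\circ\times_VV_1\lra V_1.
\]
The pullback of $X_1$ to $Q^\circ$ is finite \'etale. By Step 1 it is tamely ramified at the generic points of $D_Q$. By Theorem \ref{log} \textbf{(iii)}, the normalization of $Q$ in this cover is projective and log smooth over $(S,E)$. It is a log model of $X_1$, and hence of $U$.
\end{proof}

We can now prove Theorem \ref{main} when ${\rm char}\,K=0$. Let $\X$ and $Z$ be as in that theorem. Embed $\X$ in some $\PP^r_\VR$ so that no coordinate vanishes identically on it, and let $U\subseteq\X_K\setminus Z$ be the locus where all coordinates are nonzero. Take a log model $(Y,D)$ of $U$. After enlarging the base, the ratios of the coordinates are units on $Y^\circ$. By Theorem \ref{log} \textbf{(ii)} we may assume that they define a morphism $Y\to\PP^r_S$.

Apply Theorem \ref{comb} and extend scalars to $\VR$. The result is a projective polystable pair $(\Y,\D)$ with $\Y_K\setminus\D=Y^\circ_K$. The scheme $\Y$ is integral, so its morphism to $\PP^r_\VR$ factors through $\X$. It is birational onto $\X$ and maps $\Y_K\setminus\D$ into $U$. This proves the theorem in this case.

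\section{End of the proofs}\label{SecEnd}

\subsection{Theorem \ref{main} in positive characteristic}
Assume that ${\rm char}\,K>0$. Choose an algebraically closed field $K'$ of characteristic zero with a valuation ring $\VR_1$ whose residue field is $K$. Let $\VR'\subseteq\VR_1$ be the preimage of $\VR$. It is a valuation ring of $K'$ with residue field $k$, so the theorem holds over $\VR'$.

Embed $\X\subseteq\PP^r_\VR$ as above. Choose a smooth affine dense open subset $U\subseteq\X_K\setminus Z$, on which all coordinates are nonzero, which is a principal open subset of a hypersurface. Lifting its equations, we write $U$ as the closed fiber of an integral smooth affine $\VR_1$-scheme $\mathcal U$. Choose generators $u_1,\ldots,u_n$ of its coordinate ring with nonzero reductions, such that $u_1,\ldots,u_r$ lift the affine coordinates of $\PP^r$. After inverting them and shrinking $U$ accordingly, $\mathcal U$ is closed in the torus $\mathbb G^n_{m,\VR_1}$. Let $\X'$ be the closure of the image of
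\[
\big((1:u_1:\cdots:u_r),u_1,\ldots,u_n\big):\mathcal U_{K'}\lra\PP^r_{\VR'}\times(\PP^1_{\VR'})^n.
\]
Then $\mathcal U$ is the open subset of $\X'_{\VR_1}$ where all $u_l$ are units. Let $(\Y',\D')\to\X'$ be given by the theorem for the closed subset $\X'_{K'}\setminus\mathcal U_{K'}$.

The local ring of $\mathcal U$ at the generic point of $U$ is a valuation ring, so $\Y'\to\X'$ is an isomorphism over it. Hence one irreducible component $Y$ of $\Y'\otimes_{\VR'}K$ is birational to $U$. Let $\Y$ be its closure in $\Y'\otimes_{\VR'}\VR$. The morphism to $\PP^r_\VR$ induces a birational morphism $\Y\to\X$.

Consider a chart (\ref{chart}) of $\Y'$, and let $I_0$ be the set of $i$ such that $\pi_i$ maps to zero in $\VR$. Over $\VR$, the components of (\ref{chart}) are obtained by setting one $x_{ij}$ equal to zero for each $i\in I_0$. They are again of the form (\ref{chart}), the remaining $x_{ij}$ with $i\in I_0$ being free variables. In particular they are normal, so $\Y$ is locally \'etale over one of them. Let $\D\subseteq\Y$ be the closure of the set of points of $Y$ which lie in $\D'$ or in another component of $\Y'\otimes K$. In the chart, $\D$ is defined by the product of the equation of $\D'$ and these new free variables. Thus $(\Y,\D)$ is polystable.

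It remains to show that $Y\setminus\D$ maps into $U$. At a point $y\in Y\setminus\D$, the scheme $\Y'_{\VR_1}$ is smooth over $\VR_1$. Suppose that $u_l$ or $u_l^{-1}$ is regular and vanishes at $y$. Its restriction to $Y$ is not identically zero, so its zero scheme is flat over $\VR_1$ at $y$. That zero scheme then meets $\Y'_{K'}\setminus\D'$, where $u_l$ is a unit, which is a contradiction. Each $u_l$ defines a morphism to $\PP^1$, so all of them are units at $y$, and $y$ maps into $U$. This completes the proof of Theorem \ref{main}.\qed

\subsection{Proof of Theorem \ref{dvr}}
Extend the valuation of $A$ to an algebraic closure $K$ of its quotient field and apply Theorem \ref{main} to $\X_\VR$. The resulting pair, its charts and its morphism to $\X$ are defined over $A_1=\VR\cap K_1$ for some finite subextension $K_1$. The ring $A_1$ is a discrete valuation ring. The charts (\ref{chart}) show that the model, with the union of $\D$ and the special fiber as boundary, is log smooth over $A_1$. We conclude by the last assertion of Theorem \ref{comb}.\qed

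\subsection{Proof of Theorem \ref{val}}
Given finitely many elements of $\VR_\omega$, choose a flat projective model $\X$ of $F$ on which each of them defines a morphism to $\PP^1$. They belong to the local ring of $\X$ at the center of $\omega$, and hence to that of a polystable model $\Y\to\X$. These local rings are dominated by $\VR_\omega$ and are essentially finitely generated over $\VR$, so they form a directed family. This proves \textbf{(i)}.

Now fix one such $\Y$ and cover it by finitely many charts $\Y_l\to T_l$ as in (\ref{chart}). The function field of each $T_l$ is a rational function field $K(x)\subseteq F$. Choose $l$ such that $\omega$ is centered on $\Y_l$, and set $B=\VR_\omega\cap K(x)$. The scheme $\Y_l\times_{T_l}\Spec B$ is \'etale over the valuation ring $B$ and has generic fiber $\Spec F$. Its local ring at the center of $\omega$ is therefore a valuation ring of $F$. It is dominated by $\VR_\omega$, so it equals $\VR_\omega$, which proves \textbf{(ii)}. If $\omega|\nu$ is immediate, the residue field extension of $B\subseteq\VR_\omega$ is trivial. Then $\VR_\omega$ lies in the henselization of $B$, which proves \textbf{(iii)}.\qed

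\end{document}
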